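\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\hd}{dh}
\DeclareMathOperator{\Ave}{Ave}
\newcommand{\pt}{\widehat{\otimes}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\id}{\mathrm{id}}

\title{On the global dimension of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute homological dimensions of Banach algebras, in the sense of Helemskii, by combining averages over signs with a resolution made of dual modules. We prove that: i) $C[0,1]$, $\ell_\infty$, $K(\ell_2)$, $B(\ell_2)$ and the disc algebra have infinite global dimension; ii) a $C^*$-algebra of finite global dimension is scattered, and its irreducible representations are finite dimensional; iii) no $C^*$-algebra has global dimension one; iv) for an infinite metrizable compactum $K$, the global dimension of $C(K)$ is two if some derived set of finite order is empty, and is infinite otherwise.
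\end{abstract}

\maketitle

\section{Introduction}

The terminology is fixed in Section 2. Castillo, Cuellar, Ferenczi and Moreno \cite{ccfm} study centralizers, the maps that describe extensions of $L_\infty$-modules. There, splitting is decided by averaging. An average over a group of signs turns a linear map into one that respects supports, and an average over the signs of a disjoint family detects nontriviality. This is used alongside the fact that a locally trivial map into a space complemented in its bidual is trivial. Similar averages appear here in arbitrary degree, in a problem that is not considered in \cite{ccfm}.

The problem is to find the global dimension of the classical Banach algebras. It goes back to the work of Helemskii in the 1970s; see \cite{hebook,he31}. A commutative Banach algebra with infinite spectrum has global dimension at least two, and this value is attained by $c_0$. To our knowledge, the value has remained unknown for $C[0,1]$, $K(\ell_2)$ and $B(\ell_2)$, and it has also remained unknown whether a $C^*$-algebra can have global dimension one. We answer these questions in Theorem \ref{cstar} and Corollary \ref{notone}, and we determine the dimension of $C(K)$ for every metrizable $K$ in Theorem \ref{metrizable}. The idea is to replace the standard resolution by one whose terms are dual modules. Averaging kills the cohomology of each term, so the nontriviality of a cocycle of any degree reduces to a statement in degree one. That statement is then proved by a sign average over disjoint families.

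\section{Background}

Scalars are complex, and inner products are linear in the first variable. Algebras are unital Banach algebras, modules are unital left Banach modules, and a morphism is a bounded module map. The dimensions of a nonunital algebra are those of its unitization. Our general reference is \cite{hebook}.

\subsection{Cochains and dimensions}

Let $F$ and $Y$ be $A$-modules. An \emph{$n$-cochain} is a bounded multilinear map $c:A^n\times F\to Y$. Its coboundary is
\begin{align*}
\delta c(a_1,\dots,a_{n+1},x)={}&a_1c(a_2,\dots,a_{n+1},x)
+\sum_{i=1}^n(-1)^ic(a_1,\dots,a_ia_{i+1},\dots,a_{n+1},x)\\
&+(-1)^{n+1}c(a_1,\dots,a_n,a_{n+1}x).
\end{align*}
The cohomology of this complex is $\Ext^n_A(F,Y)$. It coincides with the continuous Hochschild cohomology $H^n(A,\mathfrak L(F,Y))$, where $\mathfrak L(F,Y)$ is the bimodule of all operators from $F$ to $Y$. The \emph{projective dimension} of $F$, the \emph{global dimension} of $A$ and the \emph{bidimension} of $A$ are
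\begin{align*}
\hd_AF&=\sup\{n:\Ext^n_A(F,Y)\neq0\text{ for some module }Y\},\\
\dg A&=\sup_F\hd_AF,\\
\db A&=\sup\{n:H^n(A,X)\neq0\text{ for some Banach bimodule }X\}.
\end{align*}
Thus $\dg A\le\db A$.

\subsection{Earlier results}\label{earlier}

Helemskii's global dimension theorem states that $\dg A\ge2$ for every commutative Banach algebra with infinite spectrum \cite{he72,hebook}. Lykova \cite{lykova} proved the same bound for infinite dimensional CCR algebras, that is, for $C^*$-algebras whose irreducible representations consist of compact operators. Aristov \cite{aristov} proved it for nonunital separable $C^*$-algebras and for infinite dimensional separable ones of type I.

Infinite values were found by Sheinberg \cite{sheinberg} for the group algebras of noncompact amenable groups, and by Moran \cite{moran} for certain nonmetrizable $C(K)$. We know of no earlier example of a separable $C^*$-algebra with $\dg A>2$. Two other theories should be kept apart from the present one: the strict dimensions of $C(K)$, which are based on the injective tensor product \cite{tabaldyev}, and the homological dimensions of Banach spaces \cite{ccg,ls}.

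\subsection{Resolutions and their cocycles}\label{resolutions}

A \emph{resolution} of a module $E$ consists of modules $Q_0=E,Q_1,Q_2,\dots$, morphisms $d:Q_j\to Q_{j-1}$ with $d^2=0$, and operators $s:Q_j\to Q_{j+1}$ such that
$$ds=\id\ \text{ on }Q_0,\qquad ds+sd=\id\ \text{ on }Q_j\quad(j\ge1).$$
The operators $s$ need not be morphisms. Put $Z_0=E$ and $Z_j=\ker d\subset Q_j$ for $j\geq1$. Then $ds=\id$ on every $Z_j$.

Given a morphism $\theta:F\to E$, define
\begin{equation}\label{cn}
c_0=\theta,\qquad c_n=\delta(s\circ c_{n-1}).
\end{equation}
Each $c_n$ is an $n$-cocycle with values in $Z_n$. Indeed, $\delta c_n=0$, and by induction $dc_n=\delta(dsc_{n-1})=\delta c_{n-1}=0$. We call $c_n$ \emph{trivial} if it is the coboundary of a cochain with values in $Z_n$. If no $c_n$ with $n\ge1$ is trivial, then $\hd_AF=\infty$.

The \emph{bar resolution} of $F$ has terms $B_j(A,F)=A^{\pt j}\pt F$, with $A$ acting on the first factor. Writing $a_{j+1}$ for an element of $F$, its maps are
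$$d(a_1\otimes\dots\otimes a_{j+1})=\sum_{i=1}^j(-1)^{i-1}a_1\otimes\dots\otimes a_ia_{i+1}\otimes\dots\otimes a_{j+1},\qquad su=1\otimes u.$$

\subsection{Amenability}\label{amenability}

If $A$ is amenable, then $H^n(A,X^*)=0$ for every dual bimodule $X^*$ and every $n\ge1$. Every $C^*$-algebra of type I is amenable. Both facts are due to Johnson \cite{johnson}.

A \emph{right invariant mean} on a semigroup $\Sigma$ is a state $\mathfrak m$ on $\ell_\infty(\Sigma)$ such that $\mathfrak m_g\,\varphi(gg')=\mathfrak m_g\,\varphi(g)$ for all $\varphi$ and all $g'\in\Sigma$. Abelian semigroups and locally finite groups have such means. The mean of a bounded function with values in a dual space is taken in the weak* sense, and it commutes with weak* continuous operators.

\section{Integral tensors}

Let $H$ be a Hilbert space, not necessarily separable. Put $E=\ell_2(H)=H\otimes_2\ell_2$, let $B(H)$ act on each coordinate, and let $(e_i)$ be the canonical basis of $\ell_2$. We shall resolve $E$ by dual modules. The spaces we use are Grothendieck's spaces of integral forms. For their description by measurable fields, compare the integral projective tensor products in \cite{peller}.

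Give the unit ball of $B(H)$ the weak operator topology, and the unit ball of $E$ the weak topology. Let $\Omega_j$ be the compact product of $j$ copies of the former and one copy of the latter.

\begin{defn}
A function on $\Omega_j$ is \emph{elementary} if it has the form
$$\phi(T_1,\dots,T_j,x)=\la T_1y_1,z_1\ra\cdots\la T_jy_j,z_j\ra\,\la x,\zeta\ra$$
with $y_i,z_i\in H$ and $\zeta\in E$. We write $W_j$ for the closed linear span of the elementary functions in $C(\Omega_j)$, and we put $Q_j=W_j^*$.
\end{defn}

Thus $Q_0=E$. Let $\nu$ be a complex measure on a measurable space $S$. An \emph{operator field} is a map $T$ from $S$ to the unit ball of $B(H)$ such that $T(\cdot)y$ is Bochner measurable for every $y\in H$. A \emph{vector field} is a Bochner measurable map from $S$ to the unit ball of $E$. Approximation by simple functions shows that pointwise products $TT'$ and $Tx$ of fields are again fields. We write
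\begin{equation}\label{rep}
q=\int T_1\otimes\dots\otimes T_j\otimes x\,d\nu
\end{equation}
for the functional $\phi\mapsto\int\phi(T_1(\omega),\dots,T_j(\omega),x(\omega))\,d\nu(\omega)$ on $W_j$. Its norm is at most $\|\nu\|$.

\begin{lemma}\label{represent}
Every $q\in Q_j$ has a representation \eqref{rep} with $\|\nu\|=\|q\|$.
\end{lemma}

\begin{proof}
By the Hahn--Banach and Riesz theorems, $q$ is given by a Radon measure $\nu$ on $\Omega_j$ with $\|\nu\|=\|q\|$. We check that the coordinate maps are fields on $S=\operatorname{supp}\nu$.

Let $u$ be a bounded weakly continuous map from $S$ to a Hilbert space with orthonormal basis $(f_\alpha)$. By Bessel's inequality, $\sum_\alpha\int|\la u,f_\alpha\ra|^2\,d|\nu|<\infty$. Hence all but countably many of the continuous functions $\la u,f_\alpha\ra$ vanish on $S$. So $u$ has separable range, and it is Bochner measurable by Pettis' theorem.
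\end{proof}

\begin{proposition}\label{resolution}
The spaces $Q_j$ form a resolution of the $B(H)$-module $E$, and every $a\in B(H)$ acts on each $Q_j$ by a weak* continuous operator of norm at most $\|a\|$.
\end{proposition}

\begin{proof}
Let $j\ge1$ and $\|a\|\le1$. The substitution $T_1\mapsto aT_1$ defines a contraction of $W_j$, because on an elementary function it replaces $z_1$ by $a^*z_1$. Its adjoint sends \eqref{rep} to
$$aq=\int aT_1\otimes T_2\otimes\dots\otimes x\,d\nu.$$
Extended by homogeneity, this formula defines the action. In the same way, fixing the first variable at $1$ maps $W_{j+1}$ contractively into $W_j$ for $j\geq0$. The adjoint of this map is
$$sq=\int1\otimes T_1\otimes\dots\otimes T_j\otimes x\,d\nu.$$

For $q$ as in \eqref{rep}, put
\begin{align*}
\partial_iq&=\int T_1\otimes\dots\otimes T_iT_{i+1}\otimes\dots\otimes x\,d\nu\qquad(1\le i<j),\\
\partial_jq&=\int T_1\otimes\dots\otimes T_{j-1}\otimes T_jx\,d\nu.
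\end{align*}
We must show that these do not depend on the representation. Representations can be added by taking disjoint unions of measure spaces. So it is enough to show that the integrals vanish when $q=0$.

Let $i<j$, and evaluate the first integral at an elementary function. The integrand contains a factor $\la T_iT_{i+1}y,z\ra$. Choose a countable orthonormal family $(f_k)$ whose closed span contains almost every $T_{i+1}(\omega)y$. Then, almost everywhere,
$$\la T_iT_{i+1}y,z\ra=\sum_k\la T_if_k,z\ra\la T_{i+1}y,f_k\ra,$$
and the partial sums are bounded by $\|y\|\|z\|$. By dominated convergence, the integral is a sum of values of $q$ at elementary functions, so it is zero. For $i=j$, it suffices by density to take $\zeta=z\otimes e_l$. We argue in the same way with
\begin{equation}\label{expand}
\la T_jx,z\otimes e_l\ra=\sum_k\la T_jf_k,z\ra\la x,f_k\otimes e_l\ra,
\end{equation}
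where now the closed span of $(f_k)$ contains the $l$-th coordinate of almost every $x(\omega)$.

Thus the $\partial_i$ are well defined morphisms, and they are contractive by Lemma \ref{represent}. Put $d=\sum_{i=1}^j(-1)^{i-1}\partial_i$ on $Q_j$. The identities required in Section \ref{resolutions} hold under the integral sign, exactly as for the bar resolution.
\end{proof}

Note that $d$ is not claimed to be weak* continuous. The modules $Q_j$ are dual, but their submodules $Z_j$ need not be, and the cohomology will be found in the latter.

\section{Infinite global dimension}

\begin{defn}
A \emph{mixing system} for $A$ is a triple $(\pi,\Sigma,h)$ in which:
\begin{itemize}
\item $\pi:A\to B(H)$ is a continuous unital homomorphism;
\item $\Sigma\subset A$ is a bounded multiplicative semigroup containing $1$, and $\pi(g)$ is unitary for every $g\in\Sigma$;
\item $h\in H$ is a unit vector, and $0$ belongs to the weak closure of $\pi(\Sigma)h$.
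\end{itemize}
The system is \emph{amenable} if $\Sigma$ has a right invariant mean or if $A$ is amenable.
\end{defn}

Through $\pi$, the resolution of Proposition \ref{resolution} becomes a resolution of $A$-modules. We omit $\pi$ when writing the action.

\begin{theorem}\label{main}
Let $(\pi,\Sigma,h)$ be an amenable mixing system for $A$, and let $\theta:F\to\ell_2(H)$ be a morphism. Suppose that there are vectors $x_i\in F$ and a constant $C$ such that $\theta x_i=h\otimes e_i$ and
\begin{equation}\label{upper}
\Big\|\sum_{i\in I}\epsilon_ig_ix_i\Big\|\le C\sqrt{|I|}
\end{equation}
for all finite sets $I$, all signs $\epsilon_i=\pm1$ and all $g_i\in\Sigma$. Then none of the cocycles $c_n$, $n\ge1$, defined by \eqref{cn} is trivial.

In particular, an algebra with an amenable mixing system satisfies
$$\hd_A\ell_2(H)=\dg A=\db A=\infty.$$
\end{theorem}

The last assertion is the case $F=\ell_2(H)$, $\theta=\id$, $x_i=h\otimes e_i$. We divide the proof into an averaging step, a descent and a test on disjoint families.

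A \emph{cochain on $\Sigma$} is a map $c:\Sigma^n\times F\to Y$ that is linear in the last variable and bounded on $\Sigma^n\times B_F$, where $B_F$ is the unit ball. Its coboundary is given by the same formula as before. Since $\Sigma$ is bounded, cochains on $A$ restrict to cochains on $\Sigma$. The first lemma is Johnson's averaging argument \cite{johnson}. In degree one it corresponds to the average over a group of units used in \cite[Section 5]{ccfm}.

\begin{lemma}\label{average}
Let $n,j\ge1$. If $\Sigma$ has a right invariant mean, every $n$-cocycle on $\Sigma$ with values in $Q_j$ is the coboundary of a cochain on $\Sigma$ with values in $Q_j$. If $A$ is amenable, the same holds for cochains on $A$.
\end{lemma}

\begin{proof}
The second assertion holds because $\mathfrak L(F,Q_j)=(F\pt W_j)^*$ is a dual bimodule. For the first, let $c$ be a cocycle, write $g^{-1}$ for the action of $\pi(g)^*$ on $Q_j$, and put
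$$b(g_1,\dots,g_{n-1},x)=\mathfrak m_g\;g^{-1}c(g,g_1,\dots,g_{n-1},x).$$
Applying $g^{-1}$ to the identity $\delta c(g,g_1,\dots,g_n,x)=0$ gives
\begin{align*}
c(g_1,\dots,g_n,x)={}&g_1(gg_1)^{-1}c(gg_1,g_2,\dots,g_n,x)\\
&+\sum_{i=1}^{n-1}(-1)^ig^{-1}c(g,g_1,\dots,g_ig_{i+1},\dots,g_n,x)\\
&+(-1)^ng^{-1}c(g,g_1,\dots,g_{n-1},g_nx).
\end{align*}
Take the mean over $g$. By right invariance and the weak* continuity of $g_1$, the first term becomes $g_1b(g_2,\dots,g_n,x)$. Hence $c=\delta b$.
\end{proof}

The next step is a dimension shift through modules with vanishing cohomology. An argument of this kind lies behind Sheinberg's theorem \cite{sheinberg}.

\begin{lemma}\label{descent}
If some $c_n$ with $n\ge1$ is trivial, there is an operator $\rho:F\to Q_1$ such that $d\rho=\theta$ and $\rho(gx)=g\rho(x)$ for all $g\in\Sigma$ and $x\in F$.
\end{lemma}

\begin{proof}
We work with cochains on $\Sigma$ if $\Sigma$ has a right invariant mean, and with cochains on $A$ otherwise. Suppose that $c_k=\delta b$, where $k\ge1$ and $b$ takes values in $Z_k$. By \eqref{cn}, $sc_{k-1}-b$ is a $(k-1)$-cocycle with values in $Q_k$, and
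$$d(sc_{k-1}-b)=c_{k-1}.$$
If $k\ge2$, Lemma \ref{average} gives $sc_{k-1}-b=\delta b'$. Then $c_{k-1}=\delta(db')$, and $db'$ takes values in $Z_{k-1}$. Starting from $k=n$, we therefore reach $k=1$. At that point $\rho=s\theta-b$ is a $0$-cocycle with $d\rho=\theta$, which is the assertion.
\end{proof}

The last lemma is related to Helemskii's theorem that $\ell_2(H)$ is not a projective $B(H)$-module when $H$ is infinite dimensional \cite{hespatial}. We need a statement that applies to the larger module $Q_1$ and uses only the action of $\Sigma$.

\begin{lemma}\label{test}
There is no sequence $(q_i)$ in $Q_1$ such that $dq_i=h\otimes e_i$ and, for some constant $C$,
\begin{equation}\label{upperq}
\Big\|\sum_{i\in I}\epsilon_ig_iq_i\Big\|\le C\sqrt{|I|}
\end{equation}
for all finite sets $I$, all signs $\epsilon_i$ and all $g_i\in\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $(q_i)$ is such a sequence. For $q=\int T\otimes x\,d\nu\in Q_1$ and $y,z\in H$, put
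$$q[y,z]=\int\la Ty,z\ra\,x\,d\nu\in E.$$
The number $\la q[y,z],\zeta\ra$ is the value of $q$ at an elementary function. So $q[y,z]$ depends only on $q$, and $\|q[y,z]\|\le\|q\|\|y\|\|z\|$. Moreover, $(gq)[y,gz]=q[y,z]$ for $g\in\Sigma$.

\medskip
\textbf{Claim.} \emph{For every unit vector $y\in H$, the vectors $v_i=q_i[y,h]$ tend to zero in norm.}

By \eqref{upperq} with all $g_i=1$, we have $\|\sum_{i\in I}\epsilon_iv_i\|\le C\sqrt{|I|}$. This forces $(v_i)$ to be weakly null, since otherwise a suitable choice of $I$ and of the signs would give linear growth.

Assume that $\|v_i\|\ge\eta>0$ for infinitely many $i$, and fix $N$. Among these indices choose $i_1<\dots<i_N$ such that the unit vectors $u_k=v_{i_k}/\|v_{i_k}\|$ satisfy $|\la u_k,u_l\ra|\le1/N$ for $k\ne l$. Since the system is mixing, we can also choose $g_1,\dots,g_N\in\Sigma$ successively so that the unit vectors $h_k=g_kh$ satisfy $|\la h_k,h_l\ra|\le1/N$ for $k\neq l$. Both Gram matrices have norm at most $2$. By the Cauchy--Schwarz inequality, the functions
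$$\phi_\epsilon(T,x)=\sum_{k=1}^N\epsilon_k\la Ty,h_k\ra\la x,u_k\ra$$
have norm at most $2$ in $W_1$. Averaging over the signs removes the off-diagonal terms, so
$$\Ave_\epsilon\Big(\sum_{l=1}^N\epsilon_lg_lq_{i_l}\Big)(\phi_\epsilon)
=\sum_{k=1}^N\big\la(g_kq_{i_k})[y,h_k],u_k\big\ra=\sum_{k=1}^N\|v_{i_k}\|.$$
Hence $N\eta\le2C\sqrt N$ for every $N$. This is impossible, and the claim follows.

\medskip
Let $(f_\alpha)$ be an orthonormal basis of $H$, and put
$$t_{i\alpha}=\big\la q_i[f_\alpha,h],f_\alpha\otimes e_i\big\ra.$$
Represent $q_i$ as in \eqref{rep}. Its vector field is essentially separably valued, so only countably many $\alpha$ contribute to the expansion \eqref{expand}. Integrating that expansion gives
$$\sum_\alpha t_{i\alpha}=\la dq_i,h\otimes e_i\ra=1.$$
The series converges absolutely, by the Cauchy--Schwarz inequality. On the other hand, the claim shows that $t_{i\alpha}\to0$ as $i\to\infty$ for each fixed $\alpha$. A gliding hump therefore produces indices $i_1<i_2<\cdots$ and pairwise disjoint finite sets $J_1,J_2,\dots$ such that
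$$\operatorname{Re}\sum_{\alpha\in J_k}t_{i_k\alpha}\ge\frac12\qquad(k\ge1).$$

Consider the functions
$$\psi_\epsilon(T,x)=\sum_{k=1}^N\epsilon_k\sum_{\alpha\in J_k}\la Tf_\alpha,h\ra\la x,f_\alpha\otimes e_{i_k}\ra.$$
Since the sets $J_k$ are disjoint, the inequalities of Cauchy--Schwarz and Bessel give $|\psi_\epsilon(T,x)|\le\|T^*h\|\|x\|\le1$. A second average over the signs yields
$$\frac N2\le\operatorname{Re}\Ave_\epsilon\Big(\sum_{l=1}^N\epsilon_lq_{i_l}\Big)(\psi_\epsilon)\le C\sqrt N,$$
which is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If some $c_n$ were trivial, Lemma \ref{descent} would provide an operator $\rho$. By \eqref{upper}, the vectors $q_i=\rho(x_i)$ would then contradict Lemma \ref{test}.
\end{proof}

\subsection{Examples}\label{examples}

Each of the following algebras has an amenable mixing system, and hence infinite global dimension.

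\begin{enumerate}
\item For $C[0,1]$ and $L_\infty[0,1]$, take $H=L_2[0,1]$, $h=1$ and $\Sigma=\{e^{2\pi ikt}:k\in\mathbb Z\}$.

\item For $B(\ell_2)$ and the unitization of $K(\ell_2)$, take $H=\ell_2$ and $h=e_1$. Let $\Sigma$ be the locally finite group of finitely supported permutations of the basis.

\item For the disc algebra and $H^\infty$, take $H=L_2(\mathbb T)$, $h=1$ and $\Sigma=\{z^k:k\ge0\}$. These examples are the reason for allowing semigroups.

\item Let $\Delta=\{0,1\}^{\mathbb N}$ carry its Haar measure. For $C(\Delta)$, take $H=L_2(\Delta)$ and $h=1$, and let $\Sigma$ be the group of Walsh functions. Here Theorem \ref{main} also applies to the inclusion
$$\theta:C(\Delta,\ell_2)\longrightarrow L_2(\Delta,\ell_2)=\ell_2(H),$$
with $x_i$ the constant function $e_i$. Indeed, \eqref{upper} is then an equality with $C=1$.
\end{enumerate}

\subsection{$C^*$-algebras}

A $C^*$-algebra is scattered if and only if each of its self-adjoint elements has countable spectrum \cite{huruya}. Scattered $C^*$-algebras are of type I \cite{jensen}.

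\begin{theorem}\label{cstar}
Let $A$ be a $C^*$-algebra that is not scattered or has an infinite dimensional irreducible representation. Then some $*$-representation of $A$ on a Hilbert space has infinite projective dimension. In particular, $\dg A=\db A=\infty$.
\end{theorem}

\begin{proof}
We may adjoin a unit. By Theorem \ref{main}, it is enough to find an amenable mixing system in which $\pi$ is a $*$-representation.

Suppose first that $A$ is not scattered. Choose a self-adjoint element $a$ with $\|a\|<1$ and uncountable spectrum. The spectrum of the unitary $u=e^{ia}$ is uncountable, so it carries a nonatomic probability measure $\mu$. Extend $\mu$ from $C^*(u)$ to a state of $A$, and let $(\pi,H,h)$ be the associated GNS triple. The closed span of the vectors $\pi(u)^kh$, $k\in\mathbb Z$, is identified with $L_2(\mu)$, and $\pi(u)^kh$ corresponds to $z^k$. For $f\in L_2(\mu)$, the measure $\bar f\mu$ has no atoms. Wiener's theorem therefore gives
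$$\frac1N\sum_{k=1}^N|\la z^k,f\ra|^2\longrightarrow0.$$
Summing this over finitely many functions $f$ shows that $0$ is in the weak closure of the orbit of $h$. So we can take the abelian group $\Sigma=\{u^k:k\in\mathbb Z\}$.

Suppose now that $A$ is scattered and that $\pi$ is an irreducible representation on an infinite dimensional space $H$. Then $A$ is of type I, and hence amenable. Let $\Sigma$ be its unitary group, and let $h$ be any unit vector. By Kadison's transitivity theorem, $\pi(\Sigma)h$ is the whole unit sphere of $H$. Its weak closure contains $0$.
\end{proof}

The theorem covers every infinite dimensional von Neumann algebra, since such an algebra contains $\ell_\infty$ and so is not scattered. It also covers every infinite dimensional simple $C^*$-algebra, since its irreducible representations are faithful.

\begin{corollary}\label{notone}
Every infinite dimensional $C^*$-algebra $A$ satisfies $\dg A\ge2$. Consequently, no $C^*$-algebra has global dimension one.
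\end{corollary}

\begin{proof}
If $A$ has an infinite dimensional irreducible representation, apply Theorem \ref{cstar}. Otherwise $A$ is a CCR algebra, and Lykova's theorem, stated in Section \ref{earlier}, applies. Finite dimensional $C^*$-algebras have global dimension zero.
\end{proof}

\section{Algebras of continuous functions}

Theorem \ref{cstar} settles the case of $C(K)$ for nonscattered $K$. When $K$ is scattered there are no nonatomic measures, and a further argument is needed. Write $K^{(m)}$ for the $m$-th derived set of $K$.

\begin{defn}
A compact space $K$ has \emph{finite height} if $K^{(m)}=\emptyset$ for some integer $m$, and \emph{infinite height} otherwise.
\end{defn}

The next proof transfers a primitive of a cocycle from $K$ to the Cantor set. The successive choice of points in derived sets is in the spirit of Amir's estimates for projections \cite{amir}.

\begin{proposition}\label{height}
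If $K$ has infinite height, then $\dg C(K)=\infty$.
\end{proposition}

\begin{proof}
By Theorem \ref{cstar} we may assume that $K$ is scattered, and hence zero dimensional. Put
$$A=C(K),\qquad G=C(K,\ell_2),\qquad D=C(\Delta),\qquad F=C(\Delta,\ell_2).$$
Let $c_n^A$ and $c_n^D$ be the cocycles \eqref{cn} associated with the identity morphisms and the bar resolutions of $G$ and $F$, respectively.

First, $c_n^D$ is not trivial for any $n\ge1$. To see this, use the notation of item (4) in Section \ref{examples}. The maps $B_j(D,F)\to Q_j$ given by
$$a_1\otimes\dots\otimes a_j\otimes x\longmapsto\pi(a_1)\otimes\dots\otimes\pi(a_j)\otimes\theta x$$
are morphisms that commute with $d$ and $s$. They send $c_n^D$ to the nontrivial cocycle of Theorem \ref{main}.

It remains to show that if $c_n^A$ is trivial, then so is $c_n^D$. Suppose that $c_n^A=\delta b$, where $b$ takes values in $B_n(A,G)$ and $db=0$. Let $D_k\subset D$ consist of the functions of the first $k$ coordinates, and put $F_k=D_k\otimes\ell_2^k\subset F$. The unions of these finite dimensional spaces are dense in $D$ and $F$. Let $R_k$ be the algebraic tensor product
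$$R_k=D_k^{\otimes n}\otimes(D_k\otimes\ell_2)\subset B_n(D,F).$$
It is isomorphic to a finite direct sum of copies of $\ell_2$, so it is a reflexive closed subspace.

\medskip
Fix $m\ge1$. For $k=0,\dots,m$ we choose a clopen partition $(U_w)_{w\in\{0,1\}^k}$ of $K$, points $t_w\in K^{(m-k)}$ and clopen sets $V_w$ such that
$$t_w\in V_w\subset U_w,\qquad U_w=U_{w0}\cup U_{w1},\qquad V_{w0}\cup V_{w1}\subset V_w,$$
the last two conditions being required for $k<m$. The partition of level $k$ defines isometric embeddings $\jmath:D_k\to A$ and $\jmath:F_k\to G$, by sending the indicator of the cylinder $w$ to $1_{U_w}$. These embeddings preserve products and are consistent as $k$ increases. We also require the following.

\begin{itemize}
\item[$(*)$] If $a_1,\dots,a_{n-1}$ are in the unit ball of $D_k$ and $x$ is in the unit ball of $F_k$, then $b(\jmath a_1,\dots,\jmath a_{n-1},\jmath x)$ is within $1/m$ of a finite sum of elementary tensors whose factors are constant on each $V_w$, $w\in\{0,1\}^k$.
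\end{itemize}

Start with $U_\emptyset=K$ and any $t_\emptyset\in K^{(m)}$. Once the partition and the points of level $k$ are chosen, the values of $b$ that occur in $(*)$ form a compact set. Locally constant functions are dense in $A$ and in $G$. So this set can be approximated within $1/m$ by finitely many sums of elementary tensors with locally constant factors. Take the neighbourhoods $V_w$ so small that all these factors are constant on them and the required inclusions hold. If $k<m$, then $V_w$ contains two distinct points $t_{w0},t_{w1}$ of $K^{(m-k-1)}$, because $t_w\in K^{(m-k)}$. Split $U_w$ into two clopen sets that separate them. This completes the induction.

\medskip
Evaluation at the points $t_w$, $w\in\{0,1\}^m$, defines contractions $r:A\to D_m$ and $r:G\to D_m\otimes\ell_2\subset F$. They preserve products and satisfy $r\jmath=\id$. They induce contractions $r:B_j(A,G)\to B_j(D,F)$ that commute with $d$ and $s$ and satisfy $r(au)=r(a)r(u)$. On $D_m^{n-1}\times F_m$, define
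$$b_m(a_1,\dots,a_{n-1},x)=r\,b(\jmath a_1,\dots,\jmath a_{n-1},\jmath x).$$
Then
\begin{equation}\label{bm}
\|b_m\|\le\|b\|,\qquad db_m=0,\qquad\delta b_m=c_n^D\ \text{ on }D_m^n\times F_m.
\end{equation}
If $w'\in\{0,1\}^m$ extends $w$, then $t_{w'}\in V_w$. Hence $(*)$ shows that, for $k\le m$ and for arguments in the unit balls of $D_k$ and $F_k$, the value of $b_m$ is within $1/m$ of $R_k$.

Now let $m\to\infty$ along a free ultrafilter. Fix arguments in $D_k$ and $F_k$. The values of $b_m$ at these arguments are bounded, and their distance to the reflexive space $R_k$ tends to zero. They therefore have a weak limit, which we take as the value of $b_\infty$. The map $b_\infty$ is multilinear and has norm at most $\|b\|$, so it extends to $D^{n-1}\times F$. Bounded operators are weakly continuous, so \eqref{bm} gives $db_\infty=0$ and $\delta b_\infty=c_n^D$. Thus $c_n^D$ would be trivial, which it is not. We conclude that $\hd_AG=\infty$.
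\end{proof}

\begin{theorem}\label{metrizable}
For every nonempty metrizable compactum $K$,
$$\dg C(K)=\db C(K)=
\begin{cases}
0&\text{if $K$ is finite,}\\
2&\text{if $K$ is infinite and has finite height,}\\
\infty&\text{if $K$ has infinite height.}
\end{cases}$$
\end{theorem}

\begin{proof}
The third case is Proposition \ref{height}, and the first is elementary. The second is known, and we include the short argument. The lower bound is Helemskii's global dimension theorem.

For the upper bound, let $A=C(K)$ and let $I_k$ be the ideal of functions vanishing on $K^{(k)}$. Then $0=I_0\subset I_1\subset\dots\subset I_m=A$ for some $m$. As $K$ is metrizable, closed ideals of $A$ are complemented as Banach subspaces by Borsuk's theorem, and they are projective modules \cite{hebook}. Hence
$$X_k=I_{k+1}/I_k=c_0\big(K^{(k)}\setminus K^{(k+1)}\big)$$
has a projective resolution of length at most one, both as a left and as a right module. Tensoring these two resolutions shows that the bimodule $X_k\pt X_k$ has projective dimension at most two.

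The identity
$$\sum_t\lambda_te_t\otimes e_t=\Ave_\epsilon\Big(\sum_t\epsilon_t\lambda_te_t\Big)\otimes\Big(\sum_t\epsilon_te_t\Big)$$
shows that $e_t\mapsto e_t\otimes e_t$ defines a bounded bimodule map $X_k\to X_k\pt X_k$. Multiplication is a left inverse of this map. So the bimodule $X_k$ also has projective dimension at most two. The long exact sequences associated with the chain $(I_k)$ give the same bound for the bimodule $A$. That is, $\db A\le2$.
\end{proof}

For scattered $C^*$-algebras whose irreducible representations are all finite dimensional, we have not determined the global dimension beyond the cases treated in this section.

\begin{thebibliography}{99}

\bibitem{amir} D. Amir, \emph{Projections onto continuous function spaces}, Proc. Amer. Math. Soc. 15 (1964).

\bibitem{aristov} O. Yu. Aristov, \emph{The global dimension theorem for non-unital and certain other separable $C^*$-algebras}, Sb. Math. 186 (1995).

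\bibitem{ccg} F. Cabello S\'anchez, J. M. F. Castillo and R. Garc\'ia, \emph{Homological dimensions of Banach spaces}, arXiv:1908.06526.

\bibitem{ccfm} J. M. F. Castillo, W. Cuellar, V. Ferenczi and Y. Moreno, \emph{On disjointly singular centralizers}, arXiv preprint, 2019.

\bibitem{he72} A. Ya. Helemskii, \emph{The global dimension of a Banach function algebra is different from one}, Funct. Anal. Appl. 6 (1972).

\bibitem{hebook} A. Ya. Helemskii, \emph{The Homology of Banach and Topological Algebras}, Kluwer, 1989.

\bibitem{he31} A. Ya. Helemskii, \emph{31 problems of the homology of the algebras of analysis}, in: Linear and Complex Analysis Problem Book 3, Part I, Lecture Notes in Math. 1573, Springer, 1994.

\bibitem{hespatial} A. Ya. Helemskii, \emph{A description of spatially projective von Neumann algebras}, J. Operator Theory 32 (1994).

\bibitem{huruya} T. Huruya, \emph{A spectral characterization of a class of $C^*$-algebras}, Sci. Rep. Niigata Univ. Ser. A 15 (1978).

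\bibitem{jensen} H. E. Jensen, \emph{Scattered $C^*$-algebras}, Math. Scand. 41 (1977).

\bibitem{johnson} B. E. Johnson, \emph{Cohomology in Banach algebras}, Mem. Amer. Math. Soc. 127 (1972).

\bibitem{ls} C. Lambie-Hanson and D. Schrittesser, \emph{Generalized almost disjoint families and injective Banach spaces}, arXiv:2606.02040.

\bibitem{lykova} Z. A. Lykova, \emph{A lower estimate of the global homological dimension of infinite-dimensional CCR-algebras}, Russian Math. Surveys 41 (1986).

\bibitem{moran} W. Moran, \emph{The global dimension of $C(K)$}, J. London Math. Soc. (2) 17 (1978).

\bibitem{peller} V. V. Peller, \emph{Multiple operator integrals and higher operator derivatives}, J. Funct. Anal. 233 (2006).

\bibitem{sheinberg} M. V. Sheinberg, \emph{On the relative homological dimension of group algebras of locally compact groups}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

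\bibitem{tabaldyev} S. B. Tabaldyev, \emph{On strict homological dimensions of algebras of continuous functions}, Math. Notes 80 (2006).

\end{thebibliography}

\end{document}
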